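\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}{Assumption}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}

\begin{document}

\title{Gaussian asymptotics for cointegration tests in large VARs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The empirical distribution of the squared canonical correlations behind Johansen's cointegration test is known to approach the Wachter distribution in high dimensions. We show that its fluctuations are Gaussian and find their mean and covariance. In particular, Johansen's unmodified trace statistic is asymptotically normal, as conjectured by Onatski and Wang. For random walk data the centering and scaling are elementary functions of the dimensions. They apply to any fixed lag length, require only four moments of the errors, and remain valid however slowly the dimensionality grows. For cointegration and short-run dynamics of fixed rank we compute the resulting shift of the mean. For Gaussian errors we prove asymptotic normality with a growing cointegration rank and without any rank restriction on the lag coefficients.
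\end{abstract}

\section{Introduction}

The likelihood ratio (LR) test of Johansen (1988, 1991) rejects far too often when the number $p$ of series is not small relative to the sample size $T$. Onatski and Wang (2016, 2018) traced this failure to a law of large numbers. When $p/T\rightarrow c$, the empirical distribution of the squared sample canonical correlations converges to a Wachter distribution $W_{c}$, and this places the statistic well above the center of its classical limit. A law of large numbers does not, however, supply critical values. Onatski and Wang (2016) conjectured that the LR statistic, and other smooth linear statistics of the canonical correlations, are asymptotically Gaussian, both when $p$ and $T$ grow proportionally and when $T$ diverges first. In this paper we prove such limit theorems.

We work with the $p$-dimensional error correction model
\begin{equation}
\Delta X_{t}=\Pi X_{t-1}+\sum_{i=1}^{k-1}\Gamma_{i}\Delta X_{t-i}+\text{(deterministic terms)}+\varepsilon_{t},\quad t=1,...,T. \label{model}
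\end{equation}
Let $\lambda_{1}\geq...\geq\lambda_{p}$ be the squared sample canonical correlations between $\Delta X_{t}$ and $X_{t-1}$, corrected for the other regressors. The trace statistic for the hypothesis $\operatorname{rank}\Pi\leq r$ is
\[
LR_{r}=-T\sum_{i=r+1}^{p}\log(1-\lambda_{i}).
\]
The lag length will enter only through the effective sample size and the corresponding ratio,
\[
n=T-(k-1)p,\qquad c=p/n.
\]

Our main result is a central limit theorem (CLT) for the deviation of the empirical distribution from $W_{c}$, magnified $p$ times. It implies that for random walk data, whenever $p\rightarrow\infty$ and $\limsup c<1/2$,
\begin{equation}
\frac{LR_{0}/T-\mu}{\sigma(c)}\Rightarrow N(0,1),\qquad
\sigma^{2}(c)=2\log\frac{(1-c)^{3}}{(1+c)(1-2c)(1-c/2)^{4}}, \label{LRclt}
\end{equation}
with $\mu$ given in (\ref{mu}) below. The constant $1/2$ cannot be increased, because beyond it some of the $\lambda$'s equal one. Neither $\mu$ nor $\sigma$ depends on the distribution of the errors. We then extend (\ref{LRclt}) to cointegrated systems with short-run dynamics.

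The closest earlier work is the following. Onatski and Wang (2019) prove that, in a VAR(1), the extreme canonical correlations converge to the boundaries of the support of $W_{c}$, which gives the first order limit of the trace statistic. Bykhovskaya and Gorin (2022a) modify Johansen's procedure and couple the modified correlations with the Jacobi ensemble. For Gaussian errors, this yields an Airy$_{1}$ limit for a fixed number of the largest correlations. Bykhovskaya and Gorin (2022b) extend that result, and the Wachter limit, to VAR($k$). For the sum over all $p$ correlations, the coupling locates the statistic up to an error $o(p^{\epsilon})$, whereas its fluctuations are of order one. Bykhovskaya and Gorin (2022a, Section 3.1) leave both the Gaussian limit and a formula for its variance open. It turns out that the Jacobi ensemble does not give the right variance: for small $c$ it suggests $4p^{2}$ for $LR_{0}$, while (\ref{LRclt}) gives $3p^{2}$. To our knowledge, no CLT for the trace statistic with growing $p$ was previously available, even for a Gaussian VAR(1).

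Our proof passes to the orthogonal complements of the spaces spanned by the data, which replaces the unbounded summation operator by the bounded difference operator. It then introduces the $p$ series one at a time, each time removing a deterministic term that has the same average effect. Interpolations of this kind have been used for sample covariance resolvents by Cheng and Montanari (2024); see also Cheng (2026). We borrow the use of circulant matrices from Onatski and Wang (2016). Excluding outlying eigenvalues through the convergence of a characteristic polynomial is an idea used by Bordenave, Chafa\"{\i} and Garc\'{\i}a-Zelada (2022). Our last theorem relies on the second order Poincar\'{e} inequality of Chatterjee (2009).

Section 2 states the CLT and its consequences for the trace test. Section 3 treats cointegration and short-run dynamics. Section 4 concludes and lists what remains open. The proofs are in the Appendix.

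\section{Fluctuations around the Wachter distribution}

\subsection{The central limit theorem}

Throughout, $k\geq1$ and $q\geq0$ are fixed, and the deterministic regressors are $1,t,...,t^{q-1}$. We set $\iota=0$ if the highest term is restricted to the cointegrating relations, so that $t^{q-1}$ is appended to $X_{t-1}$ instead of being partialled out. Otherwise, including the case $q=0$, we set $\iota=1$. For example, $(q,\iota)=(1,0)$ is the model with a restricted constant, and $(2,0)$ is the model with a restricted trend. We write the data as
\begin{equation}
X_{t}=D_{t}+\Omega U_{t},\qquad t=1-k,...,T, \label{data}
\end{equation}
where $D_{t}$ is a vector polynomial of degree less than $q$ and $\Omega$ is any invertible matrix.

\begin{assumption}
\label{A1}The entries $\eta_{it}$ of $\Delta U_{t}$, $t=2-k,...,T$, are i.i.d. Their law does not depend on $p$ and has mean zero, variance one and a finite fourth moment. If $q=0$, then $k=1$ and $X_{0}=0$.
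\end{assumption}

The last convention is made because, without a constant in the model, the statistic depends on the initial level.

Let $\rho=\sqrt{(1-c)/2}$ and
\[
x(y)=\frac{(1+y)(1-c+2y)}{(1+c)^{2}y},\qquad x_{\pm}=x(\pm\rho)=\frac{(\sqrt{2}\pm\sqrt{1-c})^{2}}{(1+c)^{2}}.
\]
The function $x$ maps the disc $|y|<\rho$ conformally onto the complement of $[x_{-},x_{+}]$ in the Riemann sphere. The Wachter distribution $W_{c}$ has density
\[
\frac{1+c}{2\pi c}\frac{\sqrt{(cx_{+}-\lambda)(\lambda-cx_{-})}}{\lambda(1-\lambda)}
\]
on $[cx_{-},cx_{+}]$ and mass $\max\{0,2-1/c\}$ at one. Define
\begin{align*}
B(y)&=\frac{(1+y/\rho^{2})^{\iota}\,(1-y^{2}/\rho^{2})^{1/2}}{(1+y)^{2q+\iota}\,(1-cy)},\qquad\psi(y)=\frac{(1+c)y}{2+(1-c)y},\\
\Lambda(y,\tilde{y})&=-2\log\left(1-y\tilde{y}/\rho^{2}\right)+4\log\left(1-\psi(y)\psi(\tilde{y})\right).
\end{align*}
We let $c\rightarrow c_{0}$, and in all limits the above functions are evaluated at $c=c_{0}$. Let $\mathcal{I}=[0,x_{+}]$ if $c_{0}\leq1/2$, and $\mathcal{I}=[0,1/c_{0}]$ otherwise. We divide the $\lambda$'s by $c$, so that the case $c_{0}=0$ is not degenerate.

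\begin{theorem}
\label{main}Suppose that Assumption \ref{A1} holds, $p\rightarrow\infty$, and $c\rightarrow c_{0}\in[0,1)$.

(i) For real functions $f$ analytic in a neighborhood of $\mathcal{I}$, the variables
\[
\sum_{i=1}^{p}f(\lambda_{i}/c)-p\int f(\lambda/c)\,\mathrm{d}W_{c}(\lambda)
\]
converge jointly in distribution to Gaussian variables $Z_{f}$ with
\begin{align*}
\E Z_{f}&=-\frac{1}{2\pi\mathrm{i}}\oint f(x(y))\,\mathrm{d}\log\left[(1-c_{0}y/\rho^{2})^{q}B(y)\right],\\
\operatorname{Cov}(Z_{f},Z_{g})&=-\frac{1}{4\pi^{2}}\oint\!\!\oint f(x(y))g(x(\tilde{y}))\,\frac{\partial^{2}\Lambda}{\partial y\,\partial\tilde{y}}\,\mathrm{d}y\,\mathrm{d}\tilde{y}.
\end{align*}
The contours run counterclockwise around zero in $|y|<\rho$, and their images under $x$ closely encircle $\mathcal{I}$.

(ii) If $c_{0}<1/2$, then $\lambda_{1}/c\rightarrow x_{+}$ and $\lambda_{p-\iota}/c\rightarrow x_{-}$ in probability. If in addition $\iota=1$, then $\lambda_{p}/c\rightarrow0$ in probability.
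\end{theorem}

In contrast to the CLT for sample covariance matrices, the fourth cumulant of the errors does not appear in the limit. Part (ii) accounts for a finding in the simulations of Onatski and Wang (2016), where exactly one canonical correlation, the smallest, stayed below the Wachter quantiles.

\subsection{The trace statistic}

Let
\begin{align}
\mu={}&\left(n+p+q+\tfrac{1}{2}\right)\log(1+c)-\left(n-p-q-\iota-\tfrac{3}{2}\right)\log(1-c)\nonumber\\
&+\left(n-2p-q-\tfrac{1}{2}\right)\log(1-2c). \label{mu}
\end{align}

\begin{corollary}
\label{LR}Under Assumption \ref{A1}, the convergence (\ref{LRclt}) holds whenever $p\rightarrow\infty$ and $\limsup c<1/2$.
\end{corollary}

Thus the test that rejects when $LR_{0}>T(\mu+z_{1-\alpha}\sigma(c))$, with $z_{1-\alpha}$ the standard normal quantile, has asymptotic size $\alpha$ under Assumption \ref{A1}. As no lower bound on $p/T$ is needed, the corollary also covers the sequential asymptotics.

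\begin{corollary}
\label{seq}Let $J_{p}$ have the classical limiting distribution of $LR_{0}$ under Assumption \ref{A1}, as $T\rightarrow\infty$ with $p$ fixed. Then, as $p\rightarrow\infty$,
\[
\frac{J_{p}-2p^{2}-(2q-\iota)p}{\sqrt{3}\,p}\Rightarrow N(0,1).
\]
\end{corollary}

The mean and variance of $J_{p}$ have previously been approximated by response surfaces fitted to simulations; see Doornik (1998). For $q=0$, Corollary \ref{seq} gives the 95\% critical value $2p^{2}+1.849p$. For $p=4,8,12$ this equals $39.40$, $142.79$ and $310.19$. The values of MacKinnon, Haug and Michelis (1999) are $40.17$, $143.64$ and $311.09$.

\section{Cointegration and short-run dynamics}

In this section $q\geq1$, $p\rightarrow\infty$, and $c\rightarrow c_{0}\in(0,1/2)$. The spectral density of a stationary sequence $u_{t}$ is the function $\sum_{h}\E[u_{h}u_{0}^{\prime}]w^{h}$ on the circle $|w|=1$.

\subsection{Coefficients of fixed rank}

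Consider a Gaussian I(1) model (\ref{model}). Standardize its errors, and rotate the coordinates so that the first $m$ of them span the row and column spaces of $\Pi$ and of all the $\Gamma_{i}$. The system then splits into an $m$-dimensional VAR and an independent random walk. This motivates the next assumption, which requires neither Gaussianity nor a correct lag length.

\begin{assumption}
\label{A2}$\Delta U_{t}=(u_{t}^{\prime},\eta_{t}^{\prime})^{\prime}$, where the entries of $\eta_{t}$ are as in Assumption \ref{A1}. The sequence $u_{t}$ is $m$-dimensional, stationary, ergodic, of mean zero, and independent of $\eta$. Its law does not depend on $p$, and its spectral density $f_{u}$ is bounded and almost everywhere positive definite.
\end{assumption}

For $0<|y|<\rho$ with $y\neq c$, put
\[
z=cx(y),\qquad a=\frac{1-c-2cy}{1+c},\qquad b=1-a,\qquad\nu=\frac{c-y}{(1-c)(1+y)},
\]
\begin{equation}
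M(w)=\begin{pmatrix}z&w^{-1}-1\\ w-1&2-w-w^{-1}\end{pmatrix},\qquad
P(w)=M(w)+\nu\begin{pmatrix}z&-b\\ -b&2b\end{pmatrix}, \label{MP}
\end{equation}
and $H(w)=P(w)^{-1}$. For a matrix function $A(w)=\sum A_{j}w^{j}$, let $\TT_{k}(A)=(A_{j^{\prime}-j})_{0\leq j,j^{\prime}<k}$ be its block Toeplitz matrix. Define, at $c=c_{0}$,
\[
\Theta(y)=\det\TT_{k}(H\otimes f_{u})\big/\left(\det\TT_{k}(H)\right)^{m}.
\]

\begin{theorem}
\label{fixed}Under Assumption \ref{A2}, $\Theta$ extends analytically to $|y|<\rho$ and is positive on $[0,c_{0}]$. Theorem \ref{main}(i) holds with $B\Theta$ in place of $B$ and with $\mathcal{I}=[0,1/c_{0}]$. Let $y_{1}\leq y_{2}\leq...$ be the zeros of $\Theta$ in $(c_{0},\rho)$, counted with multiplicity. Put $\lambda_{i}^{\ast}=c_{0}x(y_{i})$, and $\lambda_{i}^{\ast}=c_{0}x_{+}$ once the zeros are exhausted. Then, for fixed $i$ and $r$, $\lambda_{i}\rightarrow\lambda_{i}^{\ast}$ in probability and
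\[
LR_{r}/T-\mu\Rightarrow N\Big(\log\frac{\Theta(0)}{\Theta(c_{0})}+\sum_{i=1}^{r}\log(1-\lambda_{i}^{\ast}),\ \sigma^{2}(c_{0})\Big).
\]
\end{theorem}

Hence the nuisance parameters shift the limit but do not change its variance. As an example, let $k=m=1$ and let $u_{t}$ be the first difference of a stationary AR(1) process with coefficient $\phi$, so that there is one cointegrating relation. Elementary integration shows that $\Theta$ is proportional to
\[
\frac{(1+y)(1-y/y_{\ast})}{(1-a\phi)^{2}},\qquad\frac{1}{y_{\ast}}=\frac{(1-\phi)(1+c_{0})}{2c_{0}}-1.
\]
So $\lambda_{1}$ separates from the Wachter support if and only if $(1-\phi)(1+c_{0})>2c_{0}(1+1/\rho)$. This is a phase transition of the kind found by Baik, Ben Arous and P\'{e}ch\'{e} (2005).

\subsection{Lag coefficients of any rank}

The Wachter limits of Onatski and Wang (2016) and Bykhovskaya and Gorin (2022b) require the $\Gamma_{i}$ to have rank $o(p)$. Asymptotic normality does not.

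\begin{assumption}
\label{A3}$\Delta U_{t}$ is a stationary Gaussian sequence of mean zero. For a fixed $\delta>0$ and an orthogonal projection $P_{0}$ of rank $p-o(p)$, its spectral density lies between $\delta(|1-w|^{2}I+P_{0})$ and $\delta^{-1}I$.
\end{assumption}

Let $A(w)=(1-w)(I-\sum\Gamma_{i}w^{i})-\Pi w$ be the characteristic polynomial of a Gaussian I(1) model (\ref{model}) with standardized errors and $\operatorname{rank}\Pi=o(p)$. The inverse spectral density of the differences is $A^{\ast}A/|1-w|^{2}$. Therefore Assumption \ref{A3} holds, with $P_{0}$ the projection on $\ker\Pi$, provided that $\Vert\Pi\Vert$, $\Vert\Gamma_{i}\Vert$ and $\sup_{|w|=1}\Vert(1-w)A(w)^{-1}\Vert$ stay bounded.

\begin{theorem}
\label{general}Suppose that Assumption \ref{A3} holds and $r=o(p)$. There exist nonrandom $\mu_{p}$ and $\sigma_{p}$, with $\sigma_{p}$ bounded away from zero and infinity, such that
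\[
(LR_{r}/T-\mu_{p})/\sigma_{p}\Rightarrow N(0,1).
\]
If all but $o(p)$ coordinates of $\Delta U_{t}$ form a standard white noise independent of the rest, one can take $\sigma_{p}=\sigma(c)$.
\end{theorem}

For model (\ref{model}), the last condition holds when $\Pi$ and the $\Gamma_{i}$ have rank $o(p)$.

\section{Conclusion}

We have shown that Johansen's canonical correlations have Gaussian fluctuations around the Wachter distribution. This gives closed form critical values for the original trace test of the random walk hypothesis, which are valid from the sequential regime up to any ratio $c<1/2$.

Several questions remain open. Theorem \ref{general} does not identify $\mu_{p}$, and for lag coefficients of full rank it does not identify $\sigma_{p}$. We have not treated a cointegration rank proportional to $p$, or the trace statistic in the boundary case $c\rightarrow1/2$. Finally, to use Theorem \ref{fixed} for testing, one needs an estimator of the shift that it describes.

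\section{Appendix}

We write $\Vert\cdot\Vert$ for the spectral norm and $\Vert\cdot\Vert_{s}$ for the Schatten norms, so that $\Vert\cdot\Vert_{2}$ is the Frobenius norm. A prime denotes transposition without conjugation. The positive constants $C$ and $\epsilon$ may change from line to line. The sign $\propto$ means equality up to a nonzero, possibly random, factor that does not depend on $y$. A tilde indicates evaluation at $\tilde{y}$.

For a real subspace $\cL$ with orthonormal basis $O$, let $P_{\cL}=OO^{\prime}$, $\det_{\cL}A=\det O^{\prime}AO$, and $A_{\cL}^{-1}=O(O^{\prime}AO)^{-1}O^{\prime}$. Suppose that $R=A_{\cL}^{-1}$ exists, $Z$ is a real matrix, and $Z^{\prime}RZ$ is invertible. Let $\cL^{\flat}$ be the subspace of $\cL$ orthogonal to the columns of $Z$. Its codimension in $\cL$ equals the number of these columns, and the Schur complement formulas give
\begin{equation}
A_{\cL^{\flat}}^{-1}=R-RZ(Z^{\prime}RZ)^{-1}Z^{\prime}R,\qquad
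\det\nolimits_{\cL^{\flat}}A=\det\nolimits_{\cL}A\,\frac{\det Z^{\prime}RZ}{\det Z^{\prime}P_{\cL}Z}. \label{schur}
\end{equation}

The $\lambda$'s do not depend on $D_{t}$ and $\Omega$ in (\ref{data}), so we take $X_{t}=U_{t}$ throughout.

\subsection{Proof of Theorem \ref{main}}

We study the normalized characteristic polynomial
\[
\chi(y)=(1+y)^{p}\left(1-\frac{cy}{\rho^{2}}\right)^{n-2p-q}\prod_{i=1}^{p}\frac{(1+c)^{2}y}{1-c}\left(x(y)-\frac{\lambda_{i}}{c}\right),\qquad\chi(0)=1.
\]

\begin{proposition}
\label{charpoly}Under the assumptions of Theorem \ref{main}, $\chi\Rightarrow Be^{\mathcal{G}}$ locally uniformly in $|y|<\rho$. Here $\mathcal{G}$ is a centered Gaussian analytic function with real Taylor coefficients and $\E\,\mathcal{G}(y)\mathcal{G}(\tilde{y})=\Lambda(y,\tilde{y})$.
\end{proposition}

We first prove a general CLT for determinants, then apply it to obtain the proposition, and finally deduce the theorem.

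\subsubsection{A CLT for compressed determinants}

Let $\xi_{1},...,\xi_{p}$ be independent vectors of length $T^{\prime}$ with i.i.d. entries distributed as $\eta_{it}$. Let $p/T^{\prime}\rightarrow\gamma<\infty$ and $\beta=\E\eta_{it}^{4}-3$.

\begin{lemma}
\label{quad}Let $A$ be a $T^{\prime}\times T^{\prime}$ array with entries in a Hilbert space and $\sum_{s,t}\Vert A_{st}\Vert^{2}\leq1$. The variables $\Vert\xi_{1}^{\prime}A\xi_{1}-\tr A\Vert^{2}$ are uniformly integrable over all such $A$ and all $T^{\prime}$.
\end{lemma}

\paragraph{Proof of Lemma \ref{quad}.}
Write the centered form as $\sum A_{tt}(\xi_{1t}^{2}-1)+\sum_{s\neq t}A_{st}\xi_{1s}\xi_{1t}$. Replace $\xi_{1t}^{2}-1$ and $\xi_{1t}$ by bounded centered functions of $\xi_{1t}$ that are within $\epsilon$ of them in $L^{2}$. By orthogonality, the sum changes by at most $C\epsilon$ in $L^{2}$. The new sum has fourth moment at most $C_{\epsilon}$. For scalar entries this follows by expansion, and in general by Minkowski's inequality over the coordinates. $\square$

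\medskip
Let $d$ be fixed, let $V_{1},...,V_{d}$ be real matrices of the same size with norms at most one, and put $Z_{i}=[V_{1}\xi_{i},...,V_{d}\xi_{i}]$. Define linear maps
\[
\Phi(A)=\E\,Z_{1}AZ_{1}^{\prime},\qquad\Psi(N)=\frac{1}{p}\E\,Z_{1}^{\prime}NZ_{1},\qquad N_{[t]}=\left((V_{j}^{\prime}NV_{l})_{tt}\right)_{j,l=1}^{d},
\]
and suppose that $\Phi(I)\geq I$. Let $\cC$ be a circle centered at zero. Let $\mathbf{M}(y)$ and the $d\times d$ matrix $K(y)$ be nonrandom, complex symmetric and continuously differentiable on $\cC$, with conjugate values at conjugate points. Let $\cL_{0}$ be a nonrandom real subspace, and $\cL_{i}$ its subspace orthogonal to $Z_{1},...,Z_{i}$. Put $\Phi_{K}=\Phi(K)$ and
\[
N_{i}=\left(\mathbf{M}+(1-i/p)\Phi_{K}\right)_{\cL_{i}}^{-1},\qquad\cS_{i}(A)=K\,\Psi\big(N_{i}\Phi(A)\tilde{N}_{i}\big)\tilde{K}.
\]
A dot denotes the derivative along $\cC$. We write $\Tr$ for the trace of an operator on $d\times d$ matrices, and $\mathfrak{t}$ for the transposition operator.

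\begin{proposition}
\label{flow}Suppose that, uniformly in $y,\tilde{y}\in\cC$:

(a) $\dot{\mathbf{M}}$, $K$, $\dot{K}$, $K^{-1}$ and $N_{0}$ have bounded norms, and $\Vert N_{0}\Vert_{2}^{2}=O(p)$;

(b) $\Psi(N_{0})=K^{-1}+O(1/p)$ and $\sum_{t}\Vert(N_{0})_{[t]}-(p/T^{\prime})K^{-1}\Vert^{2}=o(p)$;

(c) $\cS_{0}$ converges to an operator $\cS_{y,\tilde{y}}$ with spectral radius less than one.

\noindent Then, with probability approaching one, $\cL_{p}$ has codimension $pd$ in $\cL_{0}$ and
\[
\det\nolimits_{\cL_{p}}\mathbf{M}\propto\det\nolimits_{\cL_{0}}(\mathbf{M}+\Phi_{K})\,(\det K)^{-p}\,e^{\ell(y)}\quad\text{on }\cC.
\]
Here $\sup_{\cC}|\ell|=O_{\mathrm{P}}(1)$, and $\ell$ converges in distribution in $L^{1}(\cC)$ to a Gaussian process with mean and covariance
\[
\tfrac{1}{2}\Tr\left[\log(I-\cS_{y,y})\,\mathfrak{t}\right]-\tfrac{1}{2}\beta\gamma d\qquad\text{and}\qquad-2\Tr\log(I-\cS_{y,\tilde{y}})+\beta\gamma d^{2}.
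\]
\end{proposition}

\paragraph{Proof of Proposition \ref{flow}.}
\textit{Step 1: one step of the recursion.} Let
\[
\delta_{i}=\Psi(N_{i})-K^{-1},\qquad\cW_{i}=1+\Vert N_{i}\Vert_{6}^{6}/p+p^{2}\Vert\delta_{i}\Vert_{2}^{2}.
\]
In describing step $i$, we write $N,\delta,\cW$ for the values at $i-1$, and $Z=Z_{i}$. Expectations and $L^{s}$ norms within a step are conditional on the past. Put
\[
R=N(I-\Phi_{K}N/p)^{-1},\quad h=Z^{\prime}RZ/p,\quad e=h-\Psi(R),\quad F=RZh^{-1}Z^{\prime}R/p.
\]
By (\ref{schur}), $N_{i}=R-F$, and step $i$ multiplies the compressed determinant by a factor proportional to
\begin{equation}
\det h\,/\det(I+\Phi_{K}R/p). \label{factor}
\end{equation}
Since $R-N=R\Phi_{K}N/p$, we have $N_{i}-N=\Delta_{1}+\Delta_{2}+\Delta_{3}$, where
\[
\Delta_{1}=\frac{R(\Phi_{K}-ZKZ^{\prime})R}{p},\quad\Delta_{2}=\frac{RZ(K-h^{-1})Z^{\prime}R}{p},\quad\Delta_{3}=-\frac{R\Phi_{K}R\Phi_{K}N}{p^{2}}.
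\]
Note that $\E\Delta_{1}=0$. By Lemma \ref{quad}, for any matrix $A$ determined by the past,
\begin{equation}
\Vert Z^{\prime}AZ-p\Psi(A)\Vert_{L^{2}}\leq C\Vert A\Vert_{2},\qquad\Vert Z^{\prime}AZ\Vert_{L^{2}}\leq C\Vert A\Vert_{1}. \label{qf}
\end{equation}

\textit{Step 2: stopping.} Let $\cS^{(s)}=\cS(I-s\cS)^{-1}$ for $s\in[0,1]$. Choose $C_{0}$ larger than all values of $\Vert N_{0}\Vert_{2}^{2}/p$ and of $1+|\tr K^{-1}\cS_{y,\bar{y}}^{(s)}(I)\bar{K}^{-1}|$. Fix a large $L$. Call state $i$ \textit{regular} if
\[
\int_{\cC}\cW_{i}\,|\mathrm{d}y|\leq L\qquad\text{and}\qquad\sup_{\cC}\Vert N_{i}\Vert_{2}^{2}\leq C_{0}p.
\]
Below, $p$ is large given $L$, and the constants $C$ do not depend on $L$.

We have $\dot{N}=NAN$ with $\Vert A\Vert\leq C$, and similarly for $R$. Hence $1/\Vert N\Vert$ is Lipschitz on $\cC$, and in a regular state so is $\delta$. Integrating near the points where $\Vert N\Vert$ and $\Vert\delta\Vert$ are largest gives $\sup\Vert N\Vert^{5}\leq CLp$ and $\sup\Vert\delta\Vert^{3}\leq CL/p^{2}$. Thus, in a regular state,
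\begin{equation}
\sup\Vert N\Vert\leq p^{1/4},\qquad\sup\Vert\delta\Vert\leq p^{-3/5},\qquad\Vert N\Vert_{s}^{s}\leq Cp\cW\ \text{ for }2\leq s\leq6. \label{regular}
\end{equation}
In particular $R$ exists, $\Vert R\Vert_{s}\leq2\Vert N\Vert_{s}$, and $\Psi(R)=K^{-1}+\delta+O(1/p)$.

Call a step from a regular state \textit{good} if $\Vert K\Vert\Vert e\Vert\leq1/4$ and $\Vert RZ\Vert_{2}^{2}\leq(4dC_{0}+1)p$ everywhere on $\cC$, and \textit{bad} otherwise. Regard $e$ and $\Vert RZ\Vert_{2}^{2}/p$ as quadratic forms with coefficients in the Sobolev space $W^{1,2}(\cC)$, whose norm controls the supremum norm. By (\ref{regular}), the squared norms of the coefficients sum to at most $CL/p$. Lemma \ref{quad} therefore gives, for any fixed $\epsilon>0$,
\begin{equation}
\E\Vert e\Vert_{W^{1,2}}^{2}\leq CL/p,\qquad\Pr(\sup\Vert e\Vert>\epsilon)=o(1/p),\qquad\Pr(\text{bad})=o(1/p). \label{bad}
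\end{equation}
On a good step, $\Vert h^{-1}\Vert+\Vert F\Vert_{1}\leq C$ and $K-h^{-1}=KeK+O(\Vert\delta\Vert+1/p+\Vert e\Vert^{2})$. At each $y$ we have $\Vert e\Vert_{L^{2}}\leq Cp^{-1/2}$, and also $\E\,1_{\text{good}}e=-\E\,1_{\text{bad}}e$. It follows that
\begin{equation}
\Vert1_{\text{good}}(K-h^{-1})\Vert_{L^{2}}\leq Cp^{-1/2},\qquad\Vert\E\,1_{\text{good}}(K-h^{-1})\Vert\leq C(\Vert\delta\Vert+1/p). \label{hinv}
\end{equation}
We freeze the process at the first state that is not regular, or just before the first bad step. Let $\tau$ be the index of the last state reached.

\textit{Step 3: the growth of $\cW$.} We claim that the frozen process satisfies
\begin{equation}
\E\,\cW_{i}\leq(1+C/p)\cW\quad\text{at each }y. \label{lyap}
\end{equation}
Consider a good step. Let $Y=(R^{\ast}R)^{2}R^{\ast}$ and $m_{l}=\tr Z^{\prime}(R^{\ast}R)^{l/2}Z/p$. Expand $\Vert R-F\Vert_{6}^{6}$. A term with $j\geq2$ factors $F$ or $F^{\ast}$ is the trace of a product of bounded matrices and of $j$ matrices $Z^{\prime}AZ/p$. Each $A$ is an alternating word in $R$ and $R^{\ast}$ of length $l\geq2$, and the numbers $l-2$ add up to $6-j$. Since $R$ is symmetric and $Z$ is real, $\Vert Z^{\prime}AZ\Vert/p\leq m_{l}$. As $m_{l}$ is log-convex in $l$ and $m_{2}\leq C$, such a term is at most $C(1+m_{6})$. By convexity, $\Vert N\Vert_{6}^{6}\geq\Vert R\Vert_{6}^{6}+6\operatorname{Re}\tr Y(N-R)$. Together, these give
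\[
\Vert N_{i}\Vert_{6}^{6}-\Vert N\Vert_{6}^{6}\leq6\operatorname{Re}\tr Y(\Delta_{1}+\Delta_{2}+\Delta_{3})+C(1+m_{6}).
\]
Here $\E m_{6}\leq C\cW$ and $|\tr Y\Delta_{3}|\leq C\Vert N\Vert_{8}^{8}/p^{2}\leq C\cW$. For $\Delta_{1}$ use $\E\,1_{\text{good}}\Delta_{1}=-\E\,1_{\text{bad}}\Delta_{1}$ and (\ref{bad}), and for $\Delta_{2}$ use (\ref{hinv}). By (\ref{qf}) and the Cauchy--Schwarz inequality, each contributes at most $Cp^{-1/2}\Vert R\Vert_{7}^{7}/p\leq C\cW$ in expectation. So the expected increment of $\Vert N\Vert_{6}^{6}/p$ is at most $C\cW/p$.

The increment of $\delta$ is $1_{\text{good}}\Psi(\Delta_{1}+\Delta_{2}+\Delta_{3})$. By (\ref{qf}) and (\ref{regular}),
\[
\Vert\Psi(\Delta_{1})\Vert_{L^{2}}\leq C\sqrt{\cW}p^{-3/2},\qquad\Vert\Psi(\Delta_{3})\Vert\leq C\sqrt{\cW}p^{-2}.
\]
The $(j,l)$ entry of $\Psi(\Delta_{2})$ is $p^{-1}\tr[(K-h^{-1})\,Z^{\prime}RV_{l}V_{j}^{\prime}RZ/p]$. The second factor under the trace is bounded on a good step. It has a bounded mean, from which it deviates by at most $C\sqrt{\cW/p}$ in $L^{2}$. With (\ref{bad}) and (\ref{hinv}), we get
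\[
\Vert\E(\delta_{i}-\delta)\Vert\leq C\Vert\delta\Vert/p+C\sqrt{\cW}/p^{2},\qquad\E\Vert\delta_{i}-\delta\Vert^{2}\leq C\cW/p^{3}.
\]
So the expected increment of $p^{2}\Vert\delta\Vert_{2}^{2}$ is also at most $C\cW/p$, which proves (\ref{lyap}).

By (a) and (b), $\cW_{0}\leq C$. Hence the unconditional mean of $\cW_{i}(y)$ is bounded. By (\ref{bad}) and the maximal inequality for supermartingales, the event $\mathcal{E}$ that no bad step occurs and $\int\cW_{i}\leq L$ for all $i\leq\tau$ has probability at least $1-C/L-o(1)$.

\textit{Step 4: the evolution of $\cS_{i}$.} Fix $y,\tilde{y}$ and $\Vert A\Vert\leq1$, and consider the increment of $\Psi(N\Phi(A)\tilde{N})$ on a good step. By (\ref{qf}), (\ref{regular}), (\ref{hinv}) and H\"{o}lder's inequality, the terms $\Psi(\Delta_{j}\Phi(A)\tilde{N})$ and $\Psi(N\Phi(A)\tilde{\Delta}_{j})$ have $L^{1}$ norms at most $C(\cW+\tilde{\cW})p^{-3/2}$. Since $\Vert R-N\Vert_{2}\leq C\sqrt{\cW/p}$, the remaining quadratic term equals, with an error of the same order,
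\[
\Psi(F\Phi(A)\tilde{F})=p^{-1}\Psi(RZA_{1}Z^{\prime}\tilde{R}),\qquad A_{1}=h^{-1}\big(Z^{\prime}R\Phi(A)\tilde{R}Z/p\big)\tilde{h}^{-1}.
\]
The map $A_{1}\mapsto\Psi(RZA_{1}Z^{\prime}\tilde{R})$ is bounded on a good step. So, again with errors of the same order, we may replace $A_{1}$ by $\cS_{i-1}(A)$, then $Z\cS_{i-1}(A)Z^{\prime}$ by its mean, and then $R,\tilde{R}$ by $N,\tilde{N}$. Thus
\[
\cS_{i}=\cS_{i-1}+\cS_{i-1}^{2}/p+\text{error}_{i},\qquad\sum_{i\leq\tau}\Vert\text{error}_{i}\Vert=O_{\mathrm{P}}(p^{-1/2}).
\]
One step changes $\Vert N\Vert_{2}$ by $O(1)$, so $\cS_{i}$ is bounded for $i\leq\tau$. As $\cS^{(s)}$ solves $\mathrm{d}\cS^{(s)}/\mathrm{d}s=(\cS^{(s)})^{2}$, Gronwall's inequality gives
\begin{equation}
\max_{i\leq\tau}\Vert\cS_{i}-\cS^{(i/p)}\Vert=o_{\mathrm{P}}(1). \label{riccati}
\end{equation}
On $\mathcal{E}$ we have $\int\Vert\dot{N}_{i}\Vert_{2}^{2}\leq CLp$. So the $\cS_{i}$ are equicontinuous in $(y,\tilde{y})$, and (\ref{riccati}) holds uniformly there. Now $N_{i}(\bar{y})=N_{i}(y)^{\ast}$ and $\Phi(I)\geq I$, so that
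\[
\Vert N_{i}\Vert_{2}^{2}/p\leq\tr\Psi(N_{i}\Phi(I)N_{i}^{\ast})=\tr K^{-1}\cS_{i}(I)\bar{K}^{-1}\quad\text{with }\tilde{y}=\bar{y}.
\]
By the choice of $C_{0}$, state $\tau$ is regular on $\mathcal{E}$, apart from an event of vanishing probability, and then $\tau=p$. Since $L$ is arbitrary, freezing has no effect on the limits derived below.

\textit{Step 5: the diagonal entries.} Let $\mathfrak{d}(N)=(N_{[t]})_{t}$, with the Euclidean norm. We have
\[
\sup_{\Vert A\Vert\leq1}\Vert\mathfrak{d}(RZAZ^{\prime}R)\Vert^{2}\leq C\sum_{t,j,l}|(V_{j}^{\prime}RV_{l}\xi_{i})_{t}|^{4},
\]
and the mean of the right hand side is at most $C\Vert R\Vert_{4}^{4}\leq Cp\cW$. Hence $\mathfrak{d}(\Delta_{1})$ is a martingale difference with second moment at most $C\cW/p$. The $L^{1}$ norms of $1_{\text{good}}\mathfrak{d}(\Delta_{2})$ and $\mathfrak{d}(\Delta_{3})$ are at most $C\sqrt{\cW}/p$. Therefore $\max_{i}\Vert\mathfrak{d}(N_{i}-N_{0})\Vert=O_{\mathrm{P}}(1)$ at each $y$. By (b), uniformly over the steps,
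\begin{equation}
\sum_{t}\Vert R_{[t]}-(p/T^{\prime})K^{-1}\Vert^{2}=o_{\mathrm{P}}(p). \label{diag}
\end{equation}

\textit{Step 6: the determinant.} By (\ref{factor}), we may take for $\ell$ the sum over the steps of
\[
\log\det(Kh)-\log\det(I+\Phi_{K}R/p)+d.
\]
Expand both logarithms in power series. Since $\tr\Phi_{K}R/p=\tr K\Psi(R)$, the terms linear in $\Psi(R)-K^{-1}$ cancel. By (\ref{regular}) and (\ref{bad}), uniformly on $\cC$,
\begin{equation}
\ell=\sum\tr Ke-\frac{1}{2}\sum\left[\tr(Ke)^{2}-\frac{\tr(\Phi_{K}R)^{2}}{p^{2}}\right]+o_{\mathrm{P}}(1). \label{ell}
\end{equation}
The identity $\operatorname{Cov}(\xi^{\prime}A_{1}\xi,\xi^{\prime}A_{2}\xi)=\tr A_{1}A_{2}+\tr A_{1}A_{2}^{\prime}+\beta\sum_{t}(A_{1})_{tt}(A_{2})_{tt}$, together with (\ref{riccati}) and (\ref{diag}), gives, uniformly in $i$,
\begin{align*}
p\,\E[\tr Ke\,\tr\tilde{K}\tilde{e}]&=2\Tr\cS_{y,\tilde{y}}^{(i/p)}+\beta\gamma d^{2}+o_{\mathrm{P}}(1),\\
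p\,\E\tr(Ke)^{2}&=\tr(\Phi_{K}R)^{2}/p+\Tr[\cS_{y,y}^{(i/p)}\mathfrak{t}]+\beta\gamma d+o_{\mathrm{P}}(1).
\end{align*}
The first sum in (\ref{ell}) is a martingale. Lemma \ref{quad} gives the Lindeberg condition, so its finite dimensional distributions are asymptotically Gaussian. By (\ref{bad}) it is bounded in probability in $W^{1,2}(\cC)$, and hence tight in the uniform norm. The second sum is uniformly $O_{\mathrm{P}}(1)$ by (\ref{bad}). At each $y$, the uniform integrability of $p\tr(Ke)^{2}$ allows us to replace its terms by their conditional means. It therefore converges in probability in $L^{1}(\cC)$. It remains to note that $\int_{0}^{1}\cS^{(s)}\mathrm{d}s=-\log(I-\cS)$. $\square$

\subsubsection{Reduction to a compressed determinant}

Let $\cA\subset\mathbb{R}^{T}$ be spanned by the coordinates of $\Delta X_{t},...,\Delta X_{t-k+1}$ and the polynomials of degree less than $q-1+\iota$. Let $\cB$ be spanned by the coordinates of $X_{t-1},...,X_{t-k}$ and the polynomials of degree less than $q$. Suppose for now that each of the two spanning sets is linearly independent. Both spaces contain the $(k-1)p+q-1+\iota$ regressors that are partialled out, so
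\[
\det\nolimits_{\cA}(zI-P_{\cB})=(z-1)^{(k-1)p+q-1+\iota}\prod_{i}(z-\lambda_{i}).
\]
Now use $\det_{\cA^{\perp}}A=\det A\,\det_{\cA}(A^{-1})$ with $A=zI-P_{\cB^{\perp}}$, whose inverse is $(zI-P_{\cB})/(z(z-1))$. This yields
\begin{equation}
\det\nolimits_{\cA^{\perp}}(zI-P_{\cB^{\perp}})=z^{1-\iota}(z-1)^{n-2p-q}\prod_{i}(z-\lambda_{i}). \label{dual}
\end{equation}
The left hand side is a polynomial in $z$. Hence, if $n-2p-q<0$, enough $\lambda$'s equal one for $\chi$ to be analytic at $y=\rho^{2}/c$, where $z=1$.

Let $\nabla:\mathbb{R}^{T}\rightarrow\mathbb{R}^{T-1}$ be given by $(\nabla v)_{t}=v_{t+1}-v_{t}$. The space $\cA_{-}=\nabla\cB$ is spanned by the coordinates of $\Delta X_{t},...,\Delta X_{t-k+1}$, $t\leq T-1$, and the polynomials of degree less than $q-1$. For a $2\times2$ function $A(w)=\sum A_{j}w^{j}$, let $[A]$ be the matrix on $\mathbb{R}^{T}\oplus\mathbb{R}^{T-1}$ obtained from $\TT_{T}(A)$ by deleting the second coordinate at time $T$. For $M$ from (\ref{MP}),
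\[
[M]=\begin{pmatrix}zI&\nabla^{\prime}\\ \nabla&\nabla\nabla^{\prime}\end{pmatrix}.
\]
If $q\geq1$, then $\cB^{\perp}=\nabla^{\prime}\cA_{-}^{\perp}$, and we put $v=0$. If $q=0$, then $\cB^{\perp}$ is the orthogonal sum of $(I-\mathbf{e}_{1}\mathbf{e}_{1}^{\prime})\nabla^{\prime}\cA_{-}^{\perp}$ and the line through the first basis vector $\mathbf{e}_{1}$, and we put $v=\mathbf{e}_{1}\oplus\nabla\mathbf{e}_{1}$. In both cases, taking the Schur complement of the lower right block shows that (\ref{dual}) is proportional to
\[
\det\nolimits_{\cA^{\perp}\oplus\cA_{-}^{\perp}}\mathbf{M},\qquad\mathbf{M}=([M]-vv^{\prime})/c.
\]

This is the setting of Proposition \ref{flow}, with $T^{\prime}=T+k-1$, $d=2k$, and $\xi_{i}=(\eta_{it})_{t}$. The matrices $V_{j}$ place one of the lags $0,...,k-1$ of $\xi_{i}$ in one of the two components, so $\Phi(I)=kI$. The space $\cL_{0}$ is the orthogonal complement of the polynomials listed for $\cA$ and $\cA_{-}$, and $\cL_{p}=\cA^{\perp}\oplus\cA_{-}^{\perp}$. The codimension statement of the proposition will supply the linear independence assumed above. For a $k\times k$ array $A$ of $2\times2$ blocks,
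\[
\Phi(A)=[\hat{A}],\qquad\hat{A}(w)=\sum_{j,j^{\prime}}A_{jj^{\prime}}w^{j^{\prime}-j}.
\]
We take $\cC$ to be any circle in the limiting disc $|y|<\rho$ that avoids $c_{0}$, $-\rho^{2}$ and, if $c_{0}>0$, $\rho^{2}/c_{0}$.

\subsubsection{The choice of $K$}

Recall (\ref{MP}), and let $\zeta=z(1+\nu)$ and $\kappa=(c-y)/((1-c^{2})y)$. Substitution gives
\begin{equation}
\begin{gathered}
\zeta-1-b\nu=\kappa a,\qquad\nu(2\zeta-b\nu)=\kappa b,\qquad z-1=(1-c)\kappa a,\\
1-a^{2}=4c(1+y)(1-cy)/(1+c)^{2}.
\end{gathered} \label{ident}
\end{equation}
The first two identities say that $\det P(w)=\kappa(1-aw)(1-a/w)$. Moreover, $1-|a|\geq2c(1-|y|)/(1+c)$. Expanding $1/\det P$, we find the Fourier coefficients of $H=P^{-1}$:
\[
H_{0}=\frac{1+\nu}{\kappa(1-a^{2})}\begin{pmatrix}2b&b\\ b&z\end{pmatrix},\qquad H_{j}=H_{-j}^{\prime}=\frac{a^{j}\operatorname{adj}P(1/a)}{\kappa(1-a^{2})}\quad(j\geq1).
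\]
Thus $H_{j}=a^{j-1}H_{1}$ and $\operatorname{rank}H_{1}\leq1$. A further substitution gives
\begin{equation}
P=M+cH_{0}^{-1},\qquad\kappa^{2}\det H_{0}=\frac{1+c}{4(1-c)y(1+y)}. \label{fixedpoint}
\end{equation}
On $\cC$, $|\kappa|$ is bounded away from zero and infinity, while $P(1)$ and $b$ are $O(c)$. Hence, even if $c\rightarrow0$,
\begin{equation}
\Vert H_{j}\Vert\leq Ce^{-\epsilon c|j|},\qquad\Vert H(w)\Vert\leq C/(c+|1-w|). \label{decay}
\end{equation}

\begin{lemma}
\label{markov}Let $Q(w)=\sum_{|j|\leq l}Q_{j}w^{j}$, $1\leq l\leq k$, be invertible on the unit circle, and connected through such functions to a positive definite one. Whenever the inverses exist,
\[
\left(\TT_{k}(Q^{-1})^{-1}\right)^{\wedge}=\left(\TT_{l}(Q^{-1})^{-1}\right)^{\wedge}+(k-l)Q.
\]
\end{lemma}

\paragraph{Proof of Lemma \ref{markov}.}
Let $Q$ be positive definite. By the matrix Fej\'{e}r--Riesz theorem, $\TT_{k}(Q^{-1})$ is the covariance matrix of $k$ consecutive values of a stationary VAR($l$). The quadratic form of its inverse is that of the first $l$ values plus $k-l$ squared standardized innovations. At the sequence $(w^{j}\alpha)_{j}$, each squared innovation equals $\alpha^{\ast}Q(w)\alpha$, which proves the identity. The general case follows by analytic continuation in the coefficients. $\square$

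\medskip
For small $y>0$, $P$ is positive definite and the $H_{j}$ are the autocovariances of a VAR(1). Its innovation covariance $H_{0}-H_{1}^{\prime}H_{0}^{-1}H_{1}$ has determinant $1/\kappa$ by the Kolmogorov--Szeg\H{o} formula, and $H_{2}=H_{1}H_{0}^{-1}H_{1}$. With $g=(1-c+2y)/(1+c)$, this gives
\begin{equation}
\begin{gathered}
\det\TT_{k}(H)=\kappa^{1-k}\det H_{0},\qquad\tr H_{0}^{-1}H_{1}=a,\\
\tr H_{0}^{-1}H_{1}H_{0}^{-1}H_{1}^{\prime}=1-(\kappa\det H_{0})^{-1}=g^{2}.
\end{gathered} \label{var1}
\end{equation}
By analyticity, these identities hold for all $0<|y|<\rho$, $y\neq c$.

We choose $K=\TT_{k}(H)^{-1}$. By (\ref{fixedpoint})--(\ref{var1}) and Cauchy's estimate, $K$, $K^{-1}$ and $\dot{K}$ are bounded on $\cC$. So is $\dot{\mathbf{M}}$, because $z/c=x(y)$. Lemma \ref{markov} gives $\hat{K}=H_{0}^{-1}+(k-1)P$. Since $1/c+k-1=T/p$, and $v=0$ unless $k=1$,
\begin{equation}
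\mathbf{M}+\Phi_{K}=\frac{T}{p}\left([P]-vv^{\prime}\right). \label{start}
\end{equation}

\subsubsection{The initial determinant}

Let $P^{\circ}$ be the block circulant matrix on $\mathbb{R}^{T}\oplus\mathbb{R}^{T}$ with symbol $P$, and let $H^{\circ}$ be its inverse. The blocks of $H^{\circ}$ are $\sum_{l}H_{j+lT}$. By (\ref{decay}), its entries are bounded, while its norm and the squared norms of its columns are $O(1/c)$. Also,
\[
\det P^{\circ}=\kappa^{T}(1-a^{T})^{2},\qquad|a|^{T}\leq e^{-\epsilon p}.
\]
All the wrap-around entries of $P^{\circ}$ involve the second coordinate at time $T$. Let $\mathbf{e}$ be the corresponding basis vector. Then $[P]$ is the compression of $P^{\circ}$ to $\mathbf{e}^{\perp}$.

Let $\pi_{0},\pi_{1},...$ be the orthonormal polynomials on $\{1,...,T\}$. Let $E$ be the matrix with columns $\mathbf{e}$, $\sqrt{c}\,\pi_{j}\oplus0$ for $j<q-1+\iota$, and $0\oplus\sqrt{c}\,\pi_{j}$ for $j<q-1$. Then $\cL_{0}$ is the orthogonal complement of these columns, and $\Vert H^{\circ}E\Vert^{2}=O(1/c)$.

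By summation by parts, the coefficient of $\pi_{j}$ at frequency $2\pi l/T$, $|l|\leq T/2$, in the unitary Fourier basis is $O(1/(1+|l|))$. By (\ref{decay}), $cH(w)$ is bounded, and $cH(e^{2\pi\mathrm{i}l/T})-cH(1)\rightarrow0$ for fixed $l$. The same bounds show that the entries of $E^{\prime}H^{\circ}E$ linking $\mathbf{e}$ to a polynomial are $O(p^{-1/2}\log p)$. Hence, up to $o(1)$, $E^{\prime}H^{\circ}E$ is block diagonal. Its blocks are $(H_{0})_{22}$ and, if $q\geq1$, $q-1$ copies of $cH(1)$ and $\iota$ copies of $cH(1)_{11}$. Their determinants are, respectively,
\[
\frac{(1+c)^{2}x}{4(1-c)\kappa(1+y)^{2}},\qquad\frac{(1+c)^{2}}{4\kappa(1+y)^{2}},\qquad\frac{(1+c)^{2}y}{(1+y)^{2}},
\]
and are bounded away from zero on $\cC$.

For $q=0$ there is a further factor $1-v^{\prime}[P]^{-1}v$. The upper left block of $[P]$ is $\zeta I$. Its Schur complement is $\mathcal{J}/\zeta$, where $\mathcal{J}=\TT_{T-1}(\det P)$ is tridiagonal and $(\mathcal{J}^{-1})_{11}=\kappa^{-1}(1-a^{2T-2})/(1-a^{2T})=\kappa^{-1}+o(c)$. Block inversion and (\ref{ident}) give
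\[
1-v^{\prime}[P]^{-1}v=\frac{\zeta-1-\kappa^{2}a^{2}(\mathcal{J}^{-1})_{11}}{\zeta}=2(1-c)\kappa y+o(1).
\]
Moreover, $\Vert[P]^{-1}v\Vert^{2}=O(1/c)$ by (\ref{schur}) and the bounds on $H^{\circ}$.

In all cases, (\ref{schur}) and (\ref{start}) now yield
\begin{equation}
\det\nolimits_{\cL_{0}}(\mathbf{M}+\Phi_{K})\propto\kappa^{T-q}\,x\,y^{\iota}(1+y)^{-2q-2\iota}(1+o(1)). \label{initial}
\end{equation}
They also show that $N_{0}$, padded with zeros, differs from $(p/T)H^{\circ}$ by a matrix of bounded rank and bounded norm. Together with (\ref{decay}), this verifies conditions (a) and (b) of Proposition \ref{flow}, and gives
\begin{equation}
\cS_{0}(A)=\frac{p}{T}\,\TT_{k}(H)^{-1}\,\TT_{k}(H\hat{A}\tilde{H})\,\TT_{k}(\tilde{H})^{-1}+o(1). \label{S0}
\end{equation}
These operators are bounded and equicontinuous in $(y,\tilde{y})$. We may therefore pass to a subsequence along which they converge uniformly. The limit of $\chi$ will not depend on the subsequence.

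\subsubsection{The mean and the covariance}

For a $2\times2$ Laurent polynomial $G$, let
\[
\cU_{k}(G)=\left(\TT_{k}(H)^{-1}\TT_{k}(HG\tilde{H})\TT_{k}(\tilde{H})^{-1}\right)^{\wedge}.
\]
The main term of (\ref{S0}) depends on $A$ only through $\hat{A}$. Hence its nonzero eigenvalues are those of $(p/T)\cU_{k}$ acting on Laurent polynomials of degree less than $k$. Apply Lemma \ref{markov} to
$Q=\left(\begin{smallmatrix}P&G\\ 0&\tilde{P}\end{smallmatrix}\right)$
and read off the upper right block. For $G$ of degree at most $l$, where $1\leq l\leq k$, we get
\[
\cU_{k}(G)=\cU_{l}(G)+(k-l)G.
\]
As $\cU_{l}(G)$ has degree less than $l$, the operator $\cU_{k}$ is block triangular with respect to the degree. Its diagonal block in degree $l\geq1$ is $(k-l)I$. This contributes eigenvalues $(k-l)p/T$, which do not depend on $y,\tilde{y}$ and stay away from one.

On constant matrices,
\[
I-\frac{p}{T}\cU_{k}=\frac{n}{T}(I-c\,\cU_{1}),\qquad\cU_{1}(G)=G+\frac{H_{0}^{-1}(H_{1}G\tilde{H}_{1}^{\prime}+H_{1}^{\prime}G\tilde{H}_{1})\tilde{H}_{0}^{-1}}{1-a\tilde{a}}.
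\]
The last numerator defines an operator of rank at most two. By (\ref{var1}), its trace is $2a\tilde{a}$ and the trace of its square is $2(a\tilde{a})^{2}+2(g\tilde{g})^{2}$. So the eigenvalues of $c\,\cU_{1}$ are $c$, $c$ and
\[
s_{\pm}=c(1\pm g\tilde{g})/(1-a\tilde{a}).
\]
Put $\omega=(2+(1-c)y)(2+(1-c)\tilde{y})(1-\psi\tilde{\psi})$. Substitution gives $1-a\tilde{a}=c\,\omega/(1+c)^{2}$ and
\begin{equation}
1-s_{+}=\frac{2(1-c^{2})(1-y\tilde{y}/\rho^{2})}{\omega},\qquad1-s_{-}=\frac{4(1-c)(1+y)(1+\tilde{y})}{\omega}. \label{eigs}
\end{equation}
These expressions are continuous at $c=0$, and they show that $s_{+}(y,\bar{y})<1$ for $|y|<\rho$. By the Cauchy--Schwarz inequality, $|s_{\pm}(y,\tilde{y})|^{2}\leq s_{+}(y,\bar{y})\,s_{+}(\tilde{y},\bar{\tilde{y}})$. This verifies condition (c).

By (\ref{eigs}), the limiting covariance of $\ell$ has the form $\Lambda(y,\tilde{y})+\varphi(y)+\varphi(\tilde{y})$, with $\varphi$ analytic in the disc. To find the mean, let $\tilde{y}=y$. Transposition corresponds to $G(w)\mapsto G(1/w)^{\prime}$, which preserves the degree and commutes with $\cU_{k}$. Since $H_{1}$ has rank at most one, $\cU_{1}$ fixes antisymmetric matrices. Thus both $s_{+}$ and $s_{-}$ belong to symmetric matrices, and all other eigenvalues are free of $y$. Here $\omega=4(1+y)(1-cy)$, so up to a constant the limiting mean of $\ell$ is
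\[
\tfrac{1}{2}\log\left[(1-s_{+})(1-s_{-})\right]=\tfrac{1}{2}\log(1-y^{2}/\rho^{2})-\log(1-cy)+\text{const}.
\]

\paragraph{Proof of Proposition \ref{charpoly}.}
By (\ref{fixedpoint}) and (\ref{var1}), $\det K\propto\kappa^{k+1}y(1+y)$. By (\ref{ident}), $z-1\propto\kappa(1-cy/\rho^{2})$. Insert these, (\ref{dual}) and (\ref{initial}) in Proposition \ref{flow}. The powers of $\kappa$ cancel, and $xy\propto(1+y)(1+y/\rho^{2})$. We obtain
\[
\chi(y)\propto(1+y/\rho^{2})^{\iota}(1+y)^{-2q-\iota}e^{\ell(y)}(1+o(1))\quad\text{on }\cC.
\]
The limit of $\ell$ has a mean and a covariance that are analytic in the disc. So its negative Fourier coefficients vanish, and it extends analytically inside $\cC$. After we subtract its mean and then its value at zero, it has covariance $\Lambda$, because $\Lambda(0,\cdot)=0$. Since $\sup|\ell|=O_{\mathrm{P}}(1)$, the function $e^{\ell}$ also converges in $L^{1}(\cC)$. Cauchy's formula and the normalization $\chi(0)=1$ give $\chi\Rightarrow Be^{\mathcal{G}}$ locally uniformly inside $\cC$. Finally, the radius of $\cC$ can be taken arbitrarily close to $\rho$. $\square$

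\subsubsection{Completing the proof}

The Stieltjes transform $m(z)=\int(\lambda-z)^{-1}\mathrm{d}W_{c}(\lambda)$ is the solution of
\[
cz(1-z)m^{2}-(c+cz-z)m+1=0
\]
with $zm\rightarrow-1$ at infinity; see the end of the proof of Theorem 1 in Onatski and Wang (2016). At $z=cx(y)$, this solution is given by $zm=-g/a$. Differentiation then verifies that
\[
\mathrm{d}\int\log(x(y)-\lambda/c)\,\mathrm{d}W_{c}(\lambda)=-\mathrm{d}\log\left[y(1+y)(1-cy/\rho^{2})^{1/c-2}\right].
\]
By Proposition \ref{charpoly}, with probability approaching one $\chi$ has no zeros on or inside the contour of Theorem \ref{main}. Its image then encircles all the $\lambda_{i}/c$, clockwise. By the residue theorem, the centered statistic in part (i) equals
\[
-\frac{1}{2\pi\mathrm{i}}\oint f(x(y))\,\mathrm{d}\log\left[(1-cy/\rho^{2})^{q}\chi(y)\right],
\]
and part (i) follows.

For $c_{0}<1/2$, the zeros of $\chi$ in the disc correspond one to one to the values $\lambda_{i}/c$ outside $[x_{-},x_{+}]$. The function $B$ has no zeros there if $\iota=0$, and one simple zero, at which $x=0$, if $\iota=1$. By Hurwitz's theorem, exactly $\iota$ of the $\lambda_{i}/c$ converge to zero and all the others approach $[x_{-},x_{+}]$. By part (i), the moments of their empirical distribution converge to those of a distribution with support $[x_{-},x_{+}]$. So both endpoints are reached, which proves part (ii). $\square$

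\subsection{Proofs of Corollaries \ref{LR} and \ref{seq}}

By passing to subsequences, we may assume that $c\rightarrow c_{0}<1/2$, so that $c_{0}<\rho$. We have $cx(c)=1$ and $1-c^{2}/\rho^{2}=(1+c)(1-2c)/(1-c)$. With $B$ evaluated at the current value of $c$, this gives the exact identity
\begin{equation}
LR_{0}/T-\mu=-\log\left(\chi(c)/B(c)\right). \label{exact}
\end{equation}
Also, $\psi(c)=c/(2-c)$, so that $\Lambda(c,c)=\sigma^{2}(c)$. For $c_{0}>0$, Corollary \ref{LR} now follows from Proposition \ref{charpoly}.

For $c_{0}=0$, the analytic function $\log(\chi/B)$ vanishes at zero and converges to $\mathcal{G}$ uniformly near zero. Hence (\ref{exact}), divided by $c$, converges to minus the derivative of $\mathcal{G}$ at zero. This derivative is $N(0,3)$, and $\sigma^{2}(c)/c^{2}\rightarrow3$.

For Corollary \ref{seq}, note that $T\mu\rightarrow2p^{2}+(2q-\iota)p$ and $T\sigma(c)\rightarrow\sqrt{3}\,p$ as $T\rightarrow\infty$ with $p$ fixed. Choose $T=T_{p}\geq p^{2}$ so large that the standardized versions of $LR_{0}$ and $J_{p}$ are within L\'{e}vy distance $1/p$, and apply Corollary \ref{LR}. $\square$

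\subsection{Proof of Theorem \ref{fixed}}

The function $\Theta$ is meromorphic in the disc, with possible poles only at $0$ and $c_{0}$. For $y\in(0,c_{0})$ we can write $H=A^{\ast}A/|1-aw|^{2}$, with $A$ a matrix polynomial of degree one. The quadratic form of $\TT_{k}(H\otimes f_{u})$ is then the integral of $\alpha^{\ast}(I\otimes f_{u})\alpha/|1-aw|^{2}$, where $\alpha(w)$ is a vector Laurent polynomial of degree at most $k$. All norms on the space of such polynomials are equivalent. Hence $\TT_{k}(H\otimes f_{u})\geq\epsilon\TT_{k}(H\otimes I_{m})$ uniformly in $y$, and $\Theta$ is bounded below by a positive constant on $(0,c_{0})$. In particular, we can choose $\cC$ to avoid its zeros.

Let $Z_{u}$ collect the $2km$ columns generated by the coordinates of $u$, and let $N_{0}$ be as in the proof of Theorem \ref{main}. Recall that $N_{0}-(p/T)H^{\circ}$ is nonrandom and has bounded rank and norm. Since $f_{u}$ is bounded, it contributes $O_{\mathrm{P}}(1)$ to $Z_{u}^{\prime}N_{0}Z_{u}$. By (\ref{decay}) with $c_{0}>0$ and the ergodic theorem,
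\[
Z_{u}^{\prime}N_{0}Z_{u}/p\rightarrow\TT_{k}(H\otimes f_{u})
\]
in probability, and uniformly on $\cC$ by equicontinuity. Passing to a subsequence, we may assume that this convergence, and the bound $\Vert Z_{u}\Vert^{2}=O(p)$, hold almost surely.

Condition on $u$, and replace $\cL_{0}$ by its subspace orthogonal to $Z_{u}$. By (\ref{schur}), this multiplies (\ref{initial}) by $\det\TT_{k}(H\otimes f_{u})$ and changes $N_{0}$ by a matrix of bounded rank and norm. Only $p-m$ series remain, so we apply Proposition \ref{flow} with $p-m$ and $(1-m/p)K$ in place of $p$ and $K$. This changes $N_{0}$ by $O(1)$ in the norm $\Vert\cdot\Vert_{1}$, and multiplies the initial determinant by $\det(I-m\Phi_{K}N_{0}/p)=e^{-md}+o(1)$. Conditions (a)--(c) and the limit $\cS$ are not affected.

The formula for $\chi$ on $\cC$ thus acquires the factor $\det\TT_{k}(H\otimes f_{u})(\det K)^{m}\rightarrow\Theta$. So a multiple of $\chi$ converges on $\cC$ to a nonzero multiple of $B\Theta e^{\mathcal{G}}$. The limit must be analytic inside $\cC$, and hence $\Theta$ has no poles. As $0\leq\lambda_{i}\leq1$ and $c_{0}>0$, the function $\chi$ has no zeros in a fixed neighborhood of the origin. So $\Theta(0)\neq0$ by Hurwitz's theorem, and
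\[
\chi\Rightarrow B\,\Theta\,e^{\mathcal{G}}/\Theta(0).
\]
The statements about linear statistics and about $\lambda_{i}$ follow as in the proof of Theorem \ref{main}. The last statement follows from (\ref{exact}) and $LR_{r}=LR_{0}+T\sum_{i\leq r}\log(1-\lambda_{i})$. $\square$

\subsection{Proof of Theorem \ref{general}}

\subsubsection{Bounds on singular values}

Let $\mathbf{Z}$ be the matrix with rows $T^{-1/2}(\Delta X_{t+1}^{\prime},...,\Delta X_{t-k+1}^{\prime})$, $t=1,...,T-1$. Let $Q$ be a nonrandom orthogonal projection of corank at most $q+2$. We claim that, with probability approaching one uniformly in $Q$,
\begin{equation}
\Vert\mathbf{Z}\Vert\leq C,\qquad\Vert Q\mathbf{Z}\alpha\Vert\geq\epsilon\Vert\alpha\Vert\ \text{ for all }\alpha,\qquad\Vert\nabla^{\prime}v\Vert\geq\epsilon\Vert v\Vert\ \text{ for }v\in\cA_{-}^{\perp}. \label{event}
\end{equation}

For a unit vector $\alpha$, the entries of $\sqrt{T}\mathbf{Z}\alpha$ form a stationary Gaussian sequence. Its spectral density lies between $\delta|1-w|^{2}\Vert\alpha(w)\Vert^{2}$ and $C$, where $\alpha(w)$ is the vector polynomial of degree $k$ with coefficients $\alpha$. The upper bound and a net argument give the first inequality. The integral of the logarithm of the lower bound is bounded below, uniformly in $\alpha$. By the Kolmogorov--Szeg\H{o} formula, the covariance determinant of $\sqrt{T}\mathbf{Z}\alpha$ is therefore at least $C^{-T}$. By interlacing, the same is true for $\sqrt{T}Q\mathbf{Z}\alpha$ on the range of $Q$. Hence
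\[
\Pr(\Vert Q\mathbf{Z}\alpha\Vert\leq2\epsilon)\leq(C\epsilon)^{T-q-3}.
\]
A net with $(C/\epsilon)^{(k+1)p}$ points gives the second inequality, since $\lim(k+1)p/T<1$.

Next, $\Delta X_{t}$ is the sum of a white noise with covariance $\delta P_{0}$ and an independent sequence. So, for a unit vector $v$,
\[
\Pr\Big(\big\Vert\sum v_{t}\Delta X_{t}\big\Vert\leq2\epsilon\sqrt{T}\Big)\leq(C\epsilon)^{p-o(p)}.
\]
Let $\mathcal{V}$ be spanned by the eigenvectors of $\nabla\nabla^{\prime}$ with the $\lfloor p/4\rfloor$ smallest eigenvalues. A net argument shows that $\Vert\sum v_{t}\Delta X_{t}\Vert\geq\epsilon\sqrt{T}\Vert v\Vert$ on $\mathcal{V}$. This sum vanishes on $\cA_{-}^{\perp}$, so the unit vectors of $\cA_{-}^{\perp}$ stay at a fixed distance from $\mathcal{V}$. The other eigenvalues of $\nabla\nabla^{\prime}$ are bounded away from zero, and the third inequality follows.

On (\ref{event}), $\lambda_{1}$ is bounded away from one. Indeed, let $v=(\alpha^{\prime}\Delta X_{t})_{t}$ and $v_{1}\in\cB$. Up to a polynomial, $\nabla(v-v_{1})$ equals $\sqrt{T}\mathbf{Z}$ times a vector whose first block is $\alpha$. Taking $Q$ to remove the polynomials, we get $2\Vert v-v_{1}\Vert\geq\epsilon\sqrt{T}\Vert\alpha\Vert\geq\epsilon\Vert v\Vert/C$.

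\subsubsection{Normal approximation}

Let $\Xi=T^{-1/2}[\Delta X_{2-k},...,\Delta X_{T}]$. Call a matrix function of a matrix \textit{tame} if, uniformly in the dimension, it is bounded in norm, its first derivative is a bounded map in each of the norms $\Vert\cdot\Vert_{1}$, $\Vert\cdot\Vert_{2}$, $\Vert\cdot\Vert$, and its second derivative is bounded from $\Vert\cdot\Vert_{2}\times\Vert\cdot\Vert_{2}$ to $\Vert\cdot\Vert_{1}$. Sums, products and compositions of tame functions are tame. A smooth compactly supported function $\varphi$ of a symmetric matrix is tame, by Fourier inversion and Duhamel's formula. So is $A\mapsto\varphi(AA^{\prime})$, which is a block of such a function of $\left(\begin{smallmatrix}0&A\\ A^{\prime}&0\end{smallmatrix}\right)$.

On (\ref{event}), the lag matrices that span $\cA$ and $\cA_{-}$, scaled by $T^{-1/2}$ and with the polynomials projected out, have singular values in $[\epsilon,C]$. Hence $P_{\cA^{\perp}}$ and $P_{\cA_{-}^{\perp}}$ coincide there with tame functions of $\Xi$. The same holds for $P_{\cB^{\perp}}$, which is the projection on the range of $\nabla^{\prime}P_{\cA_{-}^{\perp}}\nabla$, a matrix with nonzero eigenvalues in $[\epsilon^{2},4]$. Let $Y(\Xi)$ be the resulting tame symmetric extension of $P_{\cA^{\perp}}P_{\cB^{\perp}}P_{\cA^{\perp}}$. By (\ref{dual}), on (\ref{event}) its eigenvalues are $n-2p-q$ ones, the $\lambda$'s, and zeros.

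Choose a smooth compactly supported $f$ with $f(1)=0$ that equals $-\log(1-\lambda)$ from zero up to the above bound on $\lambda_{1}$. Then $LR_{0}/T$ coincides on (\ref{event}) with $F(\Xi)=\tr f(Y(\Xi))$, and everywhere
\begin{equation}
|\mathrm{d}F[A]|\leq C\Vert A\Vert_{1},\qquad|\mathrm{d}^{2}F[A,A]|\leq C\Vert A\Vert_{2}^{2}. \label{tame}
\end{equation}
As a function of the entries of the $\Delta X_{t}$, $F$ therefore has a gradient of norm at most $\kappa_{1}=C$ and a Hessian of norm at most $\kappa_{2}=C/T$. The covariance matrix $\Sigma$ of these entries has norm at most $1/\delta$. The Gaussian Poincar\'{e} inequality gives $\Var F\leq C$. By Theorem 2.2 of Chatterjee (2009), the total variation distance between $F$ and the normal variable with the same mean and variance is at most
\[
2\sqrt{5}\,\Vert\Sigma\Vert^{3/2}\kappa_{1}\kappa_{2}/\Var F\leq C/(T\Var F).
\]

On (\ref{event}), $(LR_{0}-LR_{r})/T$ is the sum of $f$ over $r$ eigenvalues of $Y$ with prescribed indices. By the Hoffman--Wielandt inequality, this sum is a $C\sqrt{r/T}$-Lipschitz function of the data, so its variance tends to zero. The first assertion of the theorem thus holds with $\sigma_{p}^{2}=\Var F$, once we show that this variance is bounded away from zero.

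For the second assertion, let $\Xi^{\circ}$ be obtained from $\Xi$ by replacing the $m=o(p)$ exceptional series by independent standard white noises. Consider the gradient of $F(\Xi)-F(\Xi^{\circ})$. By (\ref{tame}), its part along the common series has squared norm at most $C\Vert\Xi-\Xi^{\circ}\Vert_{2}^{2}/T$, and its part along the other series has squared norm at most $Cm/T$. So the variance of the difference is $O(m/T)$. Corollary \ref{LR} applies to $F(\Xi^{\circ})$, and the assertion follows.

\subsubsection{A lower bound on the variance}

Let $\phi_{J}(w)=\sum_{|j|<J}(1-|j|/J)w^{j}$ be the Fej\'{e}r kernel. Let $G_{1}=\TT_{T+k-1}(\phi_{J})$, and let $G\geq0$ be the $T\times T$ circulant matrix with the same symbol. It suffices to show that, for some fixed $J$,
\begin{equation}
\E\,\mathrm{d}F[\Xi G_{1}]\geq\epsilon T. \label{drift}
\end{equation}
Indeed, let $\mathbf{H}$ be the expected Hessian of $F$ with respect to the data. By Gaussian integration by parts, the left hand side of (\ref{drift}) is at most $CT\Vert\mathbf{H}\Vert_{2}$. Projecting $F$ on the second Wiener chaos gives $\Var F\geq\frac{1}{2}\Vert\Sigma^{1/2}\mathbf{H}\Sigma^{1/2}\Vert_{2}^{2}$. All but $o(T^{2})$ eigenvalues of $\Sigma$ are at least $\delta$, and $\Vert\mathbf{H}\Vert\leq C/T$. Hence $\Vert\mathbf{H}\Vert_{2}\leq\delta^{-1}\Vert\Sigma^{1/2}\mathbf{H}\Sigma^{1/2}\Vert_{2}+o(1)$, and (\ref{drift}) bounds $\Var F$ from below.

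We turn to (\ref{drift}). The complement of (\ref{event}) contributes $o(T)$. On (\ref{event}), compare the motion $\Xi\mapsto\Xi(I+sG_{1})$ with the motion that applies $I+sG$ to both $\cA$ and $\cB$. The filter commutes with lags and with $\nabla$ up to matrices of bounded rank. So the derivatives of $P_{\cA}$ and $P_{\cB}$ at $s=0$ under the two motions differ by matrices of bounded rank. These derivatives have bounded norms, and therefore the two derivatives of $F$ differ by $O(1)$.

Let $\cD=\cA\cap\cB$. With compatible bases, $F$ is the sum of the log Gram determinants of $\cA$ and $\cB$, minus those of $\cD$ and $\cA+\cB$. Hence
\begin{align}
\mathrm{d}F[\Xi G_{1}]&=2\tr G(P_{\cA}+P_{\cB}-P_{\cD}-P_{\cA+\cB})+O(1)\nonumber\\
&\geq2\tr G(P_{\cA}-P_{\cD})-CT/J-O(1), \label{leverage}
\end{align}
where $C$ does not depend on $J$. Here we used $P_{\cA+\cB}-P_{\cB}\leq P_{\cB^{\perp}}\leq\epsilon^{-2}\nabla^{\prime}\nabla$ and $\tr G\nabla^{\prime}\nabla=2T/J+O(1)$. At the cost of a further $O(1)$, we drop the polynomials from $\cA$ and $\cD$.

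Let $w$ be a $T$-th root of unity in the upper half-plane. Let the $T\times2$ matrix $V$, with rows $V_{t}$, contain the normalized cosine and sine at that frequency, and put $Q=I-VV^{\prime}$. Regress $\Delta X_{t}$ on its $k-1$ lags and on $V_{t}$. Let $\Gamma(L)=I-\sum\hat{\Gamma}_{i}L^{i}$ be the fitted lag polynomial, and let $\mathcal{R}$ be the $T\times p$ matrix of residuals. By (\ref{event}), with probability approaching one the $\hat{\Gamma}_{i}$ are bounded and the singular values of $\mathcal{R}$ are of exact order $\sqrt{T}$.

Let $Z_{\cA}$ be the lag matrix that spans $\cA$, and put $S_{\cA}=V^{\prime}Z_{\cA}(Z_{\cA}^{\prime}QZ_{\cA})^{-1}Z_{\cA}^{\prime}V$. Then $V^{\prime}P_{\cA}V=I-(I+S_{\cA})^{-1}$, and similarly for $\cD$. By (\ref{event}), $\Vert S_{\cA}\Vert\leq C$. Partitioned inversion gives
\[
S_{\cA}-S_{\cD}=\theta^{\prime}(\mathcal{R}^{\prime}\mathcal{R})^{-1}\theta,\qquad\theta=\sum_{t}(\Gamma(L)\Delta X_{t})V_{t}.
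\]
Consequently,
\begin{equation}
\tr V^{\prime}(P_{\cA}-P_{\cD})V\geq\Vert\theta\Vert_{2}^{2}/(CT). \label{onefreq}
\end{equation}

We claim that $\Vert\Gamma(1)\Vert_{2}^{2}\geq\epsilon p$. This is trivial for $k=1$. For $k\geq2$, write $\Gamma(L)=\Gamma(1)L^{k-1}+(1-L)\Gamma^{\flat}(L)$, where $\Gamma^{\flat}$ has degree at most $k-2$. Let $A$ and $A_{-}$ have rows $(\Gamma^{\flat}(L)\Delta X_{t})^{\prime}$ and $(\Gamma^{\flat}(L)\Delta X_{t-1})^{\prime}$. Then
\[
\Vert QA-QA_{-}-\mathcal{R}\Vert_{2}\leq C\sqrt{T}\Vert\Gamma(1)\Vert_{2}.
\]
The residuals are orthogonal to $QA_{-}$, so
\[
\Vert QA\Vert_{2}^{2}-\Vert QA_{-}\Vert_{2}^{2}\geq\Vert\mathcal{R}\Vert_{2}^{2}-CT\sqrt{p}\,\Vert\Gamma(1)\Vert_{2}.
\]
The left hand side is $O(T)$, while $\Vert\mathcal{R}\Vert_{2}^{2}\geq\epsilon pT$. This proves the claim. Since the $\hat{\Gamma}_{i}$ are bounded and $P_{0}$ has corank $o(p)$, there is a fixed $\epsilon_{1}>0$ such that $\Vert\Gamma(w)P_{0}\Vert_{2}^{2}\geq\epsilon p$ whenever $|1-w|\leq\epsilon_{1}$.

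Extend $V_{t}$ periodically. By Assumption \ref{A3}, the sample can be written as
\[
\Delta X_{t}=\sqrt{\delta/2}\,P_{0}\mathcal{N}V_{t}^{\prime}+\text{remainder}_{t},
\]
where the $p\times2$ matrix $\mathcal{N}$ is standard Gaussian and independent of the remainder. Lags of a sinusoid are annihilated by $Q$, so $\Gamma(L)$ depends on the remainder only. Given the remainder, $\theta$ is Gaussian, and its covariance has bounded norm and trace $\delta\Vert\Gamma(w)P_{0}\Vert_{2}^{2}$. By Chebyshev's inequality, $\Vert\theta\Vert_{2}^{2}\geq\epsilon p$ with probability approaching one.

The left hand side of (\ref{onefreq}) is always nonnegative. We have shown that its mean is at least some $\epsilon_{2}>0$ for all $w$ in the upper half-plane with $|1-w|\leq\epsilon_{1}$, and $\epsilon_{2}$ does not depend on $J$. For large $J$, the values $\phi_{J}(w)$ at these roots of unity add up to at least $T/3$. Hence $\E\tr G(P_{\cA}-P_{\cD})\geq\epsilon_{2}T/3-O(1)$. Taking $J$ large in (\ref{leverage}) gives (\ref{drift}), and completes the proof. $\square$

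\end{document}
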